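\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H}
\newcommand{\C}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded Morse index]{Bounded Morse Index and Multiplicity One in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the Allen-Cahn equation with bounded energy and Morse index on a closed manifold of any dimension $n+1\geq3$. We prove that a component of the limit interface with multiplicity at least two carries a {\bf positive Jacobi field}. In particular, positive Ricci curvature forces {\bf multiplicity one}. This was known for $n+1\leq7$. For the inhomogeneous equation we prove, for every metric, that the multiplicity is one wherever the prescribed mean curvature is nonzero, so that {\bf hidden interfaces do not occur} there. The main tool is an integrated form of the Wang-Wei reduction of stability to the Toda system, which needs no pointwise curvature estimate.
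\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

As $\ep\to0$, solutions of the Allen-Cahn equation with bounded energy concentrate on a minimal hypersurface, and several transition layers may collapse onto the same component. The multiplicity one conjecture of Marques and Neves \cite{MN}, proved by Zhou \cite{Zh} for the volume spectrum in dimensions $3$ to $7$, has the following counterpart for this equation.

\medskip
\noindent{\bf Problem.} {\em Suppose that solutions with bounded energy and Morse index on a closed manifold $M^{n+1}$, $n\ge2$, converge to a minimal hypersurface. Must every component of multiplicity at least two carry a positive Jacobi field?}
\medskip

Chodosh and Mantoulidis \cite{CM} gave a positive answer for $n+1=3$. Dimension four follows from the work of Florit-Simon and Serra \cite{FSS}, and Liu, Luo, Wang, Wei, Wei and Wu \cite{LLW} recently reached $n+1\leq7$. In arbitrary dimension, Guaraco, Marques and Neves \cite{GMN} treated smooth strictly stable limits, and Bellettini \cite{Be} treated mountain pass solutions when the Ricci curvature is positive. Some assumption on the index is necessary, by the examples of del Pino, Kowalczyk, Wei and Yang \cite{DKWY}.

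The results in \cite{CM,FSS,LLW} rest on an idea of Wang and Wei \cite{WW1,WW2}. The mean curvature of a layer is given by its exponential interaction with its neighbors, through a {\bf Toda system}. Stability passes to this system and makes the interaction small. In these works the idea yields $C^{2,\theta}$ estimates for the layers. That route stops at ambient dimension ten, because the Toda system has stable entire solutions in $\R^n$ for $n\geq10$.

In this paper we answer the Problem in every dimension. We keep the idea of Wang and Wei, but use it only in $L^1$. The role of the Toda interaction is played by the defect in Modica's inequality. Stability makes this defect so small that the level sets have mean curvature $O(\ep)$ in $L^1$. Since distinct layers are much more than $\ep$ apart, this accuracy suffices.

The same estimate settles a second problem. For the inhomogeneous equation, the limit consists of a phase boundary with prescribed mean curvature and possibly a minimal part of even multiplicity, the {\bf hidden interface} \cite{HT,RT}. The regularity theorem of Bellettini and Wickramasekera \cite{BW} for bounded index allows such a part, and their existence proof needs an additional argument to get around it. The sharp asymptotics of Mantoulidis \cite{Ma} assume multiplicity one. We show that bounded index excludes the hidden interface. To our knowledge this is new in every dimension.

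\section{Main results}

Let $(M^{n+1},g)$ be closed and connected, $n\geq2$. Put $W(u)=(1-u^2)^2/2$ and $\sigma=\int_{-1}^1\sqrt{2W}=4/3$. (The potential $(1-u^2)^2/4$ is obtained by rescaling.) We consider
\begin{equation}\label{AC}
\ep^2\Delta u=W'(u)-\tfrac23\,\ep h .
\end{equation}
The energy density is $e_\ep(u)=\ep|\nabla u|^2/2+W(u)/\ep$, and the Morse index is that of
\[
\mathcal Q(\varphi)=\int_M\ep^2|\nabla\varphi|^2+W''(u)\varphi^2 .
\]
We assume throughout:
\begin{itemize}
\item[{\bf(H1)}] $u_k$ solves \eqref{AC} with $\ep=\ep_k\to0$ and $h=h_k$, where $h_k\to h_\infty$ in $C^\infty(M)$;
\item[{\bf(H2)}] the energies and the Morse indices of $u_k$ are uniformly bounded.
\end{itemize}

We recall the known compactness results \cite{HT,To2,Gu,BW}. Along a subsequence, $u_k\to2\cdot1_E-1$ in $L^1$ for a set $E$ of finite perimeter, and $\sigma^{-1}e_{\ep_k}(u_k)\,dx\to\|V\|$. Here $V$ is an integral $n$-varifold with bounded mean curvature and $\|V\|\geq|D1_E|$.

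Suppose moreover that $h_k\equiv0$. Then $V$ is stationary, and $|u_k|\to1$ locally uniformly off $\spt\|V\|$. The density of $V$ is odd a.e.\ on $\partial^*E$ and even a.e.\ elsewhere. By \cite{TW,Gu}, $\spt\|V\|$ is a smooth embedded minimal hypersurface outside a closed set of dimension at most $n-7$.

\subsection{Minimal interfaces}
Let $\Sigma$ be a connected component of the regular part of $V$. Denote by $\widetilde\Sigma$ its two-sided double cover if it is one-sided, and $\Sigma$ itself otherwise. The Jacobi operator is
\[
J=\Delta_\Sigma+S,\qquad S=|A_\Sigma|^2+\Ric(\nu_\Sigma,\nu_\Sigma).
\]

\begin{thm}\label{main1}
Assume {\bf(H1)}, {\bf(H2)} and $h_k\equiv0$. If $\Sigma$ has multiplicity $m\geq2$, then there is a positive solution of $J\varphi=0$ on $\widetilde\Sigma$. In particular, $\widetilde\Sigma$ is stable.
\end{thm}

A metric is bumpy if no closed immersed minimal hypersurface has a nonzero Jacobi field.

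\begin{coro}\label{coro}
Assume {\bf(H1)}, {\bf(H2)} and $h_k\equiv0$.
\begin{itemize}
\item[(i)] If $\Ric>0$, then $\|V\|=\Hn^n\llcorner\partial^*E$. Thus the limit interface is two-sided and has multiplicity one.
\item[(ii)] If $g$ is bumpy, every component without singular points has multiplicity one.
\end{itemize}
\end{coro}

\noindent{\bf Remark:} For generic metrics in dimension eight, locally stable minimal hypersurfaces are smooth by Li and Wang \cite{LW}, so (ii) applies to all components. For generic metrics in higher dimensions, we do not exclude higher multiplicity on a component that is both singular and stable.

\subsection{Interfaces with prescribed mean curvature}

\begin{thm}\label{main2}
Assume {\bf(H1)} and {\bf(H2)}. Then $\|V\|=\Hn^n\llcorner\partial^*E$ in the open set $\{h_\infty\neq0\}$. In particular, if $h_\infty$ has no zeros, there is no hidden interface and
\[
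\lim_{k\to\infty}\int_Me_{\ep_k}(u_k)=\sigma\,\Hn^n(\partial^*E).
\]
\end{thm}

Both theorems come from one estimate.

\medskip
\noindent{\bf Key estimate (Theorem \ref{key}):} Away from finitely many points, most transition level sets $\Gamma$ satisfy $\int_\Gamma|H+h_k|\leq C\ep_k$.
\medskip

For Theorem \ref{main2} we split a level set according to the direction of its normal. On a hidden interface the two pieces would have opposite mean curvatures, which is impossible.

For Theorem \ref{main1} we compare a level set with a minimal hypersurface at $L^2$ distance $\theta$. Its sheets solve the Jacobi equation up to an error $O(\theta^2+\ep)$. If $\widetilde\Sigma$ is unstable, ordered solutions must coincide up to this error, and a Newton iteration reduces $\theta^2$ to $O(\ep)$. The sheets are then $O(\ep)$ apart, a contradiction.

Several ingredients are borrowed. For $h=0$ in Euclidean space, the identity \eqref{test} appears in Long and Zou \cite{LZ}, who work in the framework of \cite{OA}. Weighted $O(\ep^2)$ bounds for the defect are proved in \cite{LLW}. Lemma \ref{tangential} is a version of Tonegawa's tangential stability inequality \cite{To1}, which goes back to Schoen and Simon \cite{SS}; see also \cite{BW}. Locality of mean curvature was used in this subject by R\"oger and Tonegawa \cite{RT}. Measuring heights from a hypersurface fitted to the sheets is in the spirit of Almgren's center manifold.

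\medskip
\noindent{\bf Organization of the paper.} In Part I we state the key estimate and deduce Theorem \ref{main2}. Part II proves Theorem \ref{main1}, again assuming the key estimate. Its proof is given in Part III, which uses only the definitions and identities of Section \ref{sec3}.

\part{Interfaces with prescribed mean curvature}

\section{The distance function and the defect}\label{sec3}

We usually drop the index $k$, and always take $k$ large. Constants are independent of $k$.

By the index bound, after passing to a subsequence there is a finite set $P$ such that each point of $M\setminus P$ has a neighborhood in which $u_k$ is stable for large $k$, see \cite{Gu}. A partition of unity $\sum\chi_i^2=1$ then gives, for every compact $K\subset M\setminus P$,
\begin{equation}\label{stab}
\mathcal Q(\varphi)\geq-C_K\,\ep^2\int\varphi^2\qquad\text{if }\spt\varphi\subset K .
\end{equation}

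Equation \eqref{AC} has two solutions
\[
a=-1+\ep h/6+O(\ep^2),\qquad b=1+\ep h/6+O(\ep^2),
\]
with errors measured in any fixed $C^j$ norm. They are obtained by the contraction principle in $H^s(M)$, $s$ large, on which $(4-\ep^2\Delta)^{-1}$ is uniformly bounded. Since $W'$ is increasing for $|u|\geq3/4$, the maximum principle gives $a\leq u\leq b$. If $u_k\equiv a$ or $u_k\equiv b$ along a subsequence, then $V=0$ and there is nothing to prove. So we assume $a<u<b$, and write
\[
u=\bar a+wv,\qquad \bar a=\frac{a+b}2,\qquad w=\frac{b-a}2=1+O(\ep^2),\qquad |v|<1 .
\]
If $h\equiv0$, then $\bar a=0$, $w=1$ and $v=u$.

Let $I$ be the affine function that agrees with $W'$ at $a$ and $b$. Then
\begin{equation}\label{cubic}
W'(u)-I(u)=2(u-a)(u-b)(u+a+b).
\end{equation}
Put $\Delta_w=w^{-2}\Div(w^2\nabla\,\cdot)$ and $\rho=1-v^2$. The equations for $u$, $a$ and $b$ give
\begin{equation}\label{veq}
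\ep^2\Delta_wv=-2\rho\,(w^2v+3w\bar a).
\end{equation}
Define the distance function $\psi$, the defect $q$ and the measure $\omega$ by
\[
v=\tanh(\psi/\ep),\qquad q=w^2-|\nabla\psi|^2,\qquad d\omega=\ep^{-1}\rho^2\,dx .
\]
Then $\ep\nabla v=\rho\nabla\psi$, and \eqref{veq} yields
\begin{gather}
\Delta_w\psi=-\frac{2vq}{\ep}-\hat h,\qquad \hat h:=\frac{6w\bar a}{\ep}=h+O(\ep),\label{psieq}\\
\ep^2\Delta_w\rho=4v\rho\,(w^2v+3w\bar a)-2\rho^2|\nabla\psi|^2 .\label{rhoeq}
\end{gather}
For two parallel layers at distance $d$, the defect near each of them has order $e^{-2d/\ep}$, which is the interaction in the Toda system.

On a regular level set $\Gamma_t=\{v=t\}$ let $\nu=\nabla\psi/|\nabla\psi|$, let $A$ be the second fundamental form, and let $H=\Div\nu$. By the coarea formula,
\begin{equation}\label{coarea}
\int_{-1/2}^{1/2}\int_{\Gamma_t}F\,d\Hn^n\,dt=\int_{\{|v|\leq1/2\}}F\rho^{-1}|\nabla\psi|\,d\omega .
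\end{equation}
Write $q_-=\max\{-q,0\}$ and $\|F\|_{\rm Lip}=\sup|F|+{\rm Lip}(F)$.

\begin{thm}\label{key}
Let $K\subset M\setminus P$ be compact.
\begin{itemize}
\item[(a)] On $M$ we have $|\nabla\psi|\leq C$, $\omega(M)\leq C$ and $\int_Mq_-\,d\omega\leq C\ep^2$. On $\{|\psi|\leq L\ep\}$ we have $|\nabla^2\psi|\leq C(L)/\ep$.
\item[(b)] $\int_K|q|\,d\omega+\int_K|e_\ep(u)-\ep^{-1}\rho^2|\,dx\leq C\ep$.
\item[(c)] There is a set of regular values $t\in(-1/2,1/2)$, of measure at least $1/2$, for which $\Gamma=\Gamma_t$ and $\Gamma^\circ=\Gamma\cap\{|\nabla\psi|<1/2\}$ satisfy
\begin{gather}
\int_{\Gamma\cap K}|H+h|+\int_{\Gamma^\circ\cap K}(1+|A|)\leq C\ep,\label{L1}\\
\int_{(\Gamma\setminus\Gamma^\circ)\cap K}(1+|A|^2)\leq C,\label{L2}\\
\Big|\int F\,d\omega-\sigma\int_\Gamma F\Big|\leq C\ep\|F\|_{\rm Lip}\quad\text{whenever }\spt F\subset K.\label{transfer}
\end{gather}
\end{itemize}
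\end{thm}

The level sets in (c) will be called {\bf good}. The proof is postponed to Part III.

\section{No hidden interface: Proof of Theorem \ref{main2}}

We use two results on integral varifolds, applied after an isometric embedding of $M$. The first is Allard's compactness theorem \cite{Al}: integral varifolds with locally bounded masses and first variations subconverge to an integral varifold.

The second is locality. By Menne \cite[Theorem 1]{Me}, an integral varifold with locally bounded first variation is covered a.e.\ by countably many $C^2$ submanifolds, and its mean curvature vector agrees a.e.\ with theirs. Hence two such varifolds have the same mean curvature vector $\Hn^n$-a.e.\ on the set where both have positive density.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $m(x)$ be the density of $V$, and suppose the theorem fails. Then there are a ball $U_0\Subset\{h_\infty\neq0\}\setminus P$, a smooth unit vector field $e$ on $\overline{U_0}$, and a compact set $\mathcal B\subset U_0$ with $\Hn^n(\mathcal B)>0$, such that on $\mathcal B$
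\[
m>1_{\partial^*E},\qquad \mathbf n\cdot e\geq3/4 .
\]
Here $\mathbf n$ is a unit normal to the tangent plane of $V$.

Take good level sets $\Gamma_k$ for $K=\overline{U_0}$. By \eqref{L1}, \eqref{L2} and Allard's theorem, they subconverge in $U_0$ to an integral varifold. By Theorem \ref{key}(b) and \eqref{transfer} its weight is $\|V\|$, so it equals $V$.

{\bf Step 1.} Fix $\delta>0$ and an open set $U$ with $\mathcal B\subset U\Subset U_0$ and $\|V\|(\overline U\setminus\mathcal B)\leq\delta^2$. Constants below do not depend on $\delta$.

By varifold convergence, the set $\Gamma_k\cap U\cap\{|\nu\cdot e|\leq1/2\}$ has area at most $\delta^2+o(1)$. By \eqref{L1}, \eqref{L2} and the Cauchy inequality, the integral of $1+|A|$ over it is at most $C\delta+o(1)$. Since $|\nabla^\Gamma(\nu\cdot e)|\leq|A|+C$, there is a regular value $s_k\in(1/4,1/2)$ of $|\nu\cdot e|$ with
\[
\Hn^{n-1}\big(\Gamma_k\cap U\cap\{|\nu\cdot e|=s_k\}\big)\leq C\delta+o(1).
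\]
Let $\Gamma_k^\pm=\Gamma_k\cap U\cap\{\pm\nu\cdot e>s_k\}$. For vector fields $X$ compactly supported in $U$, \eqref{L1} gives
\begin{equation}\label{firstvar}
\Big|\int_{\Gamma_k^\pm}\Div_\Gamma X+h\,\nu\cdot X\Big|\leq(C\delta+o(1))\sup|X| .
\end{equation}
Thus $\Gamma_k^\pm$ subconverge to integral varifolds $V^\pm\leq V$ in $U$. Denote their densities by $m^\pm$.

{\bf Step 2.} The remainder $V-V^+-V^-$ is carried by planes whose normals satisfy $|\nu\cdot e|\leq1/2$. It therefore has no mass on $\mathcal B$, and $m^++m^-=m$ a.e.\ there.

On $\Gamma_k^\pm$ the vector $\nu$ is a continuous function of the tangent plane. Also $\nu\,\Hn^n\llcorner\Gamma_k\to D1_E$, because $\Gamma_k$ bounds a superlevel set of $v_k$ that converges to $E$. It follows that $|m^+-m^-|=1_{\partial^*E}$ a.e.\ on $\mathcal B$. Since $m>1_{\partial^*E}$, both integers $m^\pm$ are positive a.e.\ on $\mathcal B$.

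{\bf Step 3.} Passing to the limit in \eqref{firstvar}, the mean curvature vector of $V^\pm$ on $\mathcal B$ is $\pm h_\infty\mathbf n+\mathbf r^\pm$, where $\int_{\mathcal B}|\mathbf r^\pm|\,m^\pm\,d\Hn^n\leq C\delta$. By locality these two vectors agree a.e.\ on $\mathcal B$. Hence
\[
2\int_{\mathcal B}|h_\infty|\,d\Hn^n\leq C\delta .
\]
Letting $\delta\to0$ gives a contradiction.
\end{proof}

\part{Minimal interfaces}

In this part $h\equiv0$, so $v=u$ and $q=1-|\nabla\psi|^2$. We fix a component $\Sigma$ of multiplicity $m\geq2$.

\section{Reference hypersurfaces}\label{sec5}

\subsection{Definitions}
Let $D\Subset D'\Subset\widetilde\Sigma$ be smooth connected domains with nonempty boundaries, such that $\overline{D'}$ avoids the preimage of $P$. Let $\varphi_1>0$ be the first Dirichlet eigenfunction of $J$ on $D$, and put $D_r=\{\varphi_1>r\}$. By the Hopf lemma, for a small fixed $r_0$ the domains $D_r$, $r\in[r_0,3r_0]$, are connected and uniformly smooth.

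For small $\tau$, the normal exponential map is a local diffeomorphism near the closure of $\mathcal U=D'\times(-4\tau,4\tau)$. It is at most two-to-one, avoids $P$, and maps only the zero section into $\spt\|V\|$. We pull everything back to $\mathcal U$. The inequality \eqref{stab} and Theorem \ref{key} remain valid there, and $\omega\to\sigma m\,\Hn^n\llcorner D'$.

At heights at least $\tau/2$ in $\mathcal U$ we have $\rho\to0$, hence $\ep^2\Delta\rho\geq\rho$ by \eqref{rhoeq}. So $\rho\leq Ce^{-c/\ep}$ there. Vertical cutoffs placed in this region produce exponentially small errors, which we absorb without comment.

A {\bf reference} $(\Lambda,r)$, with $r\in[r_0,3r_0]$, is a minimal graph $\Lambda$ over $D_r$ of a function $\zeta$ with $\|\zeta\|_{C^6(D_r)}\leq\kappa$. Here $\kappa$ is a small constant, fixed after $r_0$ and $\tau$. We identify $\Lambda$ with $D_r$ and let $(y,z)$, $|z|<3\tau$, be its Fermi coordinates. Put
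\[
e=\nabla z,\qquad \nabla'=\nabla-e\,\partial_z,\qquad \pi(y,z)=y .
\]
Then $\nabla_ee=0$. Since $\Lambda$ is minimal,
\begin{equation}\label{Hz}
|\Delta z|+|\nabla'\Delta z|\leq C|z| .
\end{equation}
The Jacobi operator $J_\Lambda=\Delta_\Lambda+S_\Lambda$ differs from $J$ by an operator whose coefficients are $O(\kappa)$ in $C^1$. The {\bf excess} $\theta=\Theta(\Lambda,r)$ is defined by
\[
\theta^2=\ep+\int_{\{y\in D_r,\ |z|<2\tau\}}z^2\,d\omega .
\]

From now on $r\leq2r_0$ and $0<\delta\leq r_0/40$. We write
\[
D^j=D_{r+j\delta},\qquad \C^j=\{y\in D^j,\ |z|<2\tau\}.
\]
The notation $X\lesssim Y$ means $X\leq C\delta^{-\ell}Y$, with $C$ and $\ell$ independent of $k$, $\delta$ and the reference. Cutoffs $\eta$ are products of a function of $y$, with derivatives $\lesssim1$, and a fixed function of $z$ that equals $1$ for $|z|\leq\tau$.

\subsection{Tilt estimates}
The stress-energy tensor of $u$ is divergence free. Hence for compactly supported vector fields $X$,
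\begin{equation}\label{stress}
\int\Big[(1-\tfrac q2)\Div X-\langle\nabla_{\nabla\psi}X,\nabla\psi\rangle\Big]d\omega=0 .
\end{equation}
For $X=fe$ the bracket equals
\begin{equation}\label{bracket}
f_z\big(|\nabla'\psi|^2+\tfrac q2\big)-\psi_z\nabla'f\cdot\nabla'\psi+f\big[(1-\tfrac q2)\Delta z-\nabla^2z(\nabla'\psi,\nabla'\psi)\big].
\end{equation}
Take $f=\eta^2z$. If $\tau$ is small, \eqref{Hz}, Theorem \ref{key}(a) and the Cauchy inequality give
\begin{equation}\label{cacc}
\int_{\C^1}|\nabla'\psi|^2\,d\omega\lesssim\theta^2 .
\end{equation}

Where $\nabla'\psi\neq0$, let $\mathbf t=\nabla'\psi/|\nabla'\psi|$.

\begin{lem}\label{tangential}
$\displaystyle\int_{\C^2\cap\{\nabla'\psi\neq0\}}|\nabla'\psi|^2|\nabla\mathbf t|^2\,d\omega\lesssim\theta^2$.
\end{lem}

\begin{proof}
Let $Y=\nabla u-u_ze$, so that $\ep|Y|^2dx=|\nabla'\psi|^2d\omega$. Applying the commutation formula $\Delta\nabla=\nabla\Delta+\Ric$ to $u$ and to $z$, we get
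\[
\langle Y,\Delta Y\rangle=\ep^{-2}W''(u)|Y|^2+\Ric(Y,Y)-2\nabla^2z(Y,\nabla u_z)-u_z\,Y(\Delta z).
\]
Since $\nabla_ee=0$, we have $\nabla u_z=\nabla_eY+u_{zz}e+\nabla_Ye$ and $\nabla^2z(Y,e)=0$. Therefore
\[
2\nabla^2z(Y,\nabla u_z)=\partial_z\big[\nabla^2z(Y,Y)\big]+O(|Y|^2).
\]
Together with \eqref{Hz} this gives
\[
\langle Y,\Delta Y\rangle-\ep^{-2}W''(u)|Y|^2=-\partial_z\big[\nabla^2z(Y,Y)\big]+O\big(|Y|^2+z^2|\nabla u|^2\big).
\]

Now test \eqref{stab} with $\eta f$, where $f=(|Y|^2+s^2)^{1/2}$. We have $f\Delta f=\langle Y,\Delta Y\rangle+|\nabla Y|^2-|\nabla f|^2$. The term $|\nabla Y|^2-|\nabla f|^2$ is nonnegative, and is at least $|Y|^2|\nabla\mathbf t|^2$ where $Y\neq0$. Letting $s\to0$ and integrating the $\partial_z$ term by parts, we obtain
\[
\int_{\{Y\neq0\}}\eta^2|Y|^2|\nabla\mathbf t|^2\leq C\int\big(|Y|^2+z^2|\nabla u|^2\big)\big(\eta^2+|\nabla\eta|^2\big).
\]
Multiply by $\ep$ and use \eqref{cacc}.
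\end{proof}

On a level set, let $\gamma=(1-(\nu\cdot e)^2)^{1/2}$ be the tilt.

\begin{lem}\label{level}
There is a good level set $\Gamma$ such that
\[
\int_{\Gamma\cap\C^2}(z^2+\gamma^2+|H|)+\int_{\Gamma\cap\C^2\cap\{\gamma\geq1/4\}}(1+|A|)\lesssim\theta^2 .
\]
\end{lem}

\begin{proof}
By \eqref{coarea}, \eqref{cacc} and Lemma \ref{tangential}, some good level set satisfies
\[
\int_{(\Gamma\setminus\Gamma^\circ)\cap\C^2}\big(z^2+\gamma^2+\gamma^2|\nabla\mathbf t|^2\big)\lesssim\theta^2 .
\]
The integral of $|H|$ and all integrals over $\Gamma^\circ$ are $O(\ep)$ by \eqref{L1}. In particular, $\{\gamma\geq1/4\}$ has area $\lesssim\theta^2$.

On this set write $\nu=\sin\vartheta\,\mathbf t+\cos\vartheta\,e$. The vector $T=\cos\vartheta\,\mathbf t-\sin\vartheta\,e$ is a unit tangent vector. For unit tangent vectors $X,X'$,
\[
A(X,X')=(X\vartheta)\langle T,X'\rangle+O(1+|\nabla\mathbf t|).
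\]
Since $A$ is symmetric, all its entries except $A(T,T)$ are $O(1+|\nabla\mathbf t|)$. Taking the trace gives $|A|\leq|H|+C(1+|\nabla\mathbf t|)$. The Cauchy inequality finishes the proof.
\end{proof}

\section{The equation for the sheets}

We call $\theta$ {\bf small} if $\theta\leq c_0\delta^{\ell_0}$. The constants $c_0$ and $\ell_0$ are chosen so that the finitely many quantities $\lesssim\theta$ occurring below are much smaller than $\delta$ and $\kappa$. Integrals over $D^j$ use the volume of $\Lambda$.

\begin{prop}\label{sheets}
Let $\theta$ be small, and let $\Gamma$ be as in Lemma \ref{level}. There are an open set $G\subset D^3$, smooth functions $f_1<\dots<f_m$ on $G$ whose graphs lie in $\Gamma$, and a Lipschitz function $\chi:D^3\to[0,1]$ supported in $G$, such that
\begin{gather}
\int_{D^3}(1-\chi+|\nabla\chi|)+\int_G(f_\alpha^2+|\nabla f_\alpha|^2)\lesssim\theta^2,\label{s1}\\
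\Big|\int\chi f_\alpha\,J_\Lambda\varphi\Big|\lesssim\theta^2\|\varphi\|_{C^1}\qquad\text{for }\varphi\in C_c^2(D^3).\label{s2}
\end{gather}
Moreover, for every bounded function $F\geq0$,
\begin{equation}\label{s3}
\int_{\Gamma\cap\C^3}F\lesssim\sum_{\alpha=1}^m\int\chi\,F(y,f_\alpha(y))+\theta^2\sup F .
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1.} On $\{1/4<\gamma<1/2\}$ we have $|\nabla^\Gamma\gamma|\leq C(1+|A|)$. By Lemma \ref{level} there is a regular value $s\in(1/4,1/2)$ of $\gamma$ with
\[
\Hn^{n-1}(\Gamma\cap\C^2\cap\{\gamma=s\})\lesssim\theta^2 .
\]
Let $\mathcal K$ be the projection of this set to $D^2$. It is relatively closed, because $\Gamma\cap\C^2\subset\{|z|<\tau\}$.

Put $\Gamma^\flat=\Gamma\cap\C^2\cap\{\gamma<s\}$, and let $N(y)$ be the number of points of $\Gamma^\flat$ above $y$. Over $D^2\setminus\mathcal K$ the function $N$ is locally constant, and $\Gamma^\flat$ consists of $N$ ordered graphs of bounded slope.

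Orient $\Gamma^\flat$ locally by $\pi$. For a vector field $Z$ compactly supported in $D^2$, Stokes' theorem on $\Gamma^\flat$ gives $|\int N\Div Z|\lesssim\theta^2\sup|Z|$. So $N$ has total variation $\lesssim\theta^2$. By the Poincar\'e inequality, an integer median $N_0$ of $N$ satisfies
\begin{equation}\label{median}
\int_{D^2}|N-N_0|\lesssim\theta^2 .
\end{equation}

{\bf Step 2.} We claim that $N_0=m$. Fix a smooth function $F_0\geq0$ on $\mathcal U$ with $\int_DF_0=1$, supported in a small ball around a maximum point of $\varphi_1$. By \eqref{transfer}, $\int_\Gamma F_0=m+o(1)$. By Lemma \ref{level} and \eqref{median},
\[
\Big|\int_\Gamma F_0-N_0\int_\Lambda F_0\Big|\lesssim\theta .
\]
Since $\int_\Lambda F_0=1+O(\kappa)$, the claim follows.

{\bf Step 3.} Let $G=\{y\in D^3\setminus\mathcal K:N(y)=m\}$, and let $f_\alpha$ be the graphs over $G$. Cover the compact set $\mathcal K\cap\overline{D^3}$ by finitely many small balls, with radii $r_i$ satisfying $\sum r_i^{n-1}\lesssim\theta^2$. Take a Lipschitz function $\chi_0$ with values in $[0,1]$ that vanishes on these balls, equals $1$ outside their doubles, and has $\int|\nabla\chi_0|\leq C\sum r_i^{n-1}$.

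Since $\partial G\cap D^3\subset\mathcal K$, the function $\chi=\chi_01_G$ is Lipschitz. Then \eqref{s1} follows from \eqref{median} and Lemma \ref{level}. So does \eqref{s3}, because $\{\gamma\geq s\}$ has area $\lesssim\theta^2$ and $\int_{D^3\setminus G}N\lesssim\theta^2$.

{\bf Step 4.} Since $\Lambda$ is minimal, the area integrand of a graph $z=f(y)$ is $1+\frac12(|\nabla f|^2-S_\Lambda f^2)$ plus terms vanishing to third order in $(f,\nabla f)$. Vary $f_\alpha$ in the direction $\chi\varphi$. As $f_\alpha$ and $\nabla f_\alpha$ are bounded, we get
\[
\Big|\int\nabla f_\alpha\cdot\nabla(\chi\varphi)-S_\Lambda f_\alpha\chi\varphi\Big|
\leq C\|\varphi\|_{C^1}\Big[\int_{\Gamma\cap\C^2}|H|+\int_G\big(f_\alpha^2+|\nabla f_\alpha|^2+|\nabla\chi|\big)\Big].
\]
Integrate by parts once more. Every term containing $\nabla\chi$ is bounded by $C\|\varphi\|_{C^1}\int|\nabla\chi|$, and \eqref{s2} follows.
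\end{proof}

The next lemma says that the sheets are much more than $\ep$ apart.

\begin{lem}\label{apart}
Suppose that $\delta$ is fixed, and that we have references, depending on $k$, with $\theta^2\leq C\ep$. Then $\ep^{-1}\int_{D^5}\chi\,(f_m-f_1)\to+\infty$.
\end{lem}

\begin{proof}
Suppose not. By \eqref{s1}, along a subsequence there is a constant $L$ such that $f_m-f_1\leq L\ep$ on at least half of $D^5$.

On each such fiber $\psi$ takes the same value at $f_1$ and $f_m$. Hence $\psi_z=0$ at some point between them, and $|\psi|\leq C(L)\ep$ at that point. By Theorem \ref{key}(a), there is a segment of length $c(L)\ep$ in the fiber on which $\rho\geq c(L)$ and $q+|\nabla'\psi|^2=1-\psi_z^2\geq1/2$. Thus
\[
\int_{\C^1}(|q|+|\nabla'\psi|^2)\,d\omega\geq c(L)>0 .
\]
This contradicts Theorem \ref{key}(b) and \eqref{cacc}.
\end{proof}

\section{The unstable case}

\begin{prop}\label{unstable}
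$\widetilde\Sigma$ is stable.
\end{prop}

Assume the contrary. Points have zero capacity because $n\geq2$. We can therefore choose $D$ in Section \ref{sec5} so that $J\varphi_1=\lambda\varphi_1$ with $\lambda>0$.

\subsection{The sheets are close to each other}

\begin{lem}\label{close}
If $r_0$ and then $\kappa$ are chosen small enough, the sheets of Proposition \ref{sheets} satisfy $\int_{D^5}\chi\,(f_m-f_1)\lesssim\theta^2$.
\end{lem}

\begin{proof}
Let $s=r+4\delta$ and $F(x)=(x-s)_+^3/x^2$. For $x>s$,
\[
F'=\frac{(x-s)^2(x+2s)}{x^3},\qquad F''=\frac{6s^2(x-s)}{x^4},\qquad xF'-F=\frac{3s(x-s)^2}{x^2}.
\]
Writing $x=\varphi_1$, we have
\[
J\big(F(\varphi_1)\big)=F''|\nabla\varphi_1|^2+\lambda xF'-S\,(xF'-F).
\]

Put $C_0=2+6\sup_D|S|/\lambda$. Where $x\geq C_0s$, the last term is at most half of the second in absolute value. Where $s<x\leq C_0s$, we have $|\nabla\varphi_1|\geq c$ if $r_0$ is small. There the first term is at least $c(x-s)/s^2$, while the last is $O(x-s)$. Hence, for $r_0$ small and fixed, $J(F(\varphi_1))\geq c(\varphi_1-s)_+$.

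Since $|F|+|F'|+|F''|\leq C(x-s)_+$, the same inequality holds for $J_\Lambda$ when $\kappa$ is small. Now use $\varphi=F(\varphi_1)$ in \eqref{s2} for $\alpha=m$ and $\alpha=1$, and subtract. The lemma follows because $f_m>f_1$, and $\varphi_1-s\geq\delta$ on $D^5$.
\end{proof}

\subsection{Improving the reference}
We need two linear facts. Both hold uniformly over all references if $\kappa$ is small.

First, fix $p>n$. Then
\begin{equation}\label{lin1}
\|\varphi\|_{C^1}\leq C\|\varphi\|_{W^{2,p}}\leq C\|J_\Lambda\varphi\|_{L^p}\qquad\text{for }\varphi\in C_c^2(D_r).
\end{equation}
For $J$ this follows from the $L^p$ estimate and compactness, since by unique continuation a Jacobi field on $D'$ supported in $\overline D$ is zero. It passes to $J_\Lambda$ by perturbation.

Second, $J_\Lambda:C^{2,1/2}(\overline{D^j})\to C^{1/2}(\overline{D^j})$ has a uniformly bounded right inverse. For $J$, extend the data to a fixed domain between $D$ and $D'$ on which $J$ has no Dirichlet kernel, solve there, and restrict. Then perturb as before.

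\begin{lem}\label{improve}
Let $\beta=1/(n+1)$. Suppose that $\theta$ is small and $\|\zeta\|_{C^6}\leq\kappa/2$. Then there is a reference $(\Lambda',r+10\delta)$, given by a function $\zeta'$, such that
\[
\|\zeta'-\zeta\|_{C^6(D^{10})}\lesssim\theta,\qquad \Theta(\Lambda',r+10\delta)^2\lesssim\theta^{2+2\beta}+\ep .
\]
\end{lem}

\begin{proof}
{\bf Step 1.} By \eqref{s2}, \eqref{lin1} and the Hahn-Banach theorem, there is $R\in L^{p/(p-1)}(D^3)$ with $\|R\|_{L^1}\lesssim\theta^2$ such that $\xi=\chi f_1-R$ solves $J_\Lambda\xi=0$ in $D^3$. By \eqref{s1}, $\|\xi\|_{L^1}\lesssim\theta$. Interior estimates give $\|\xi\|_{C^{2,1/2}(D^4)}\lesssim\theta$. By Lemma \ref{close} and \eqref{s1},
\begin{equation}\label{near}
\int_{D^5}\chi\,|f_\alpha-\xi|\lesssim\theta^2\qquad\text{for every }\alpha .
\end{equation}

{\bf Step 2.} The linearization at $0$ of the mean curvature of normal graphs over $\Lambda$ is, up to sign, $J_\Lambda$. The right inverse and the contraction principle give $\xi'$ with $\|\xi'-\xi\|_{C^{2,1/2}(D^4)}\lesssim\theta^2$ such that $\Lambda'=\{z=\xi'(y)\}$ is minimal.

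Over $D^5\subset\widetilde\Sigma$, the hypersurface $\Lambda'$ is the graph of a function $\zeta'$ with $\|\zeta'-\zeta\|_{C^{2,1/2}}\lesssim\theta$. Both functions solve the minimal surface equation, so Schauder estimates give $\|\zeta'-\zeta\|_{C^6(D^6)}\lesssim\theta$.

Let $(y',z')$ be the Fermi coordinates of $\Lambda'$. On $\C^7$ we have
\[
{\rm dist}(y,y')+|z'-z|+|\nabla z'-\nabla z|\lesssim\theta .
\]
The functions $z'$ and $z-\xi'(y)$ both vanish on $\Lambda'$, and their gradients differ by $\lesssim\theta$. Hence
\[
|z'-(z-\xi(y))|\lesssim\theta^2+\theta|z|\quad\text{on }\C^7 .
\]
Combining this with \eqref{s3}, \eqref{near} and Lemma \ref{level}, we obtain
\begin{equation}\label{twonorms}
\int_{\Gamma\cap\C^7}|z'|\lesssim\theta^2,\qquad \int_{\Gamma\cap\C^7}\big(z'^2+|\nabla^\Gamma z'|^2\big)\lesssim\theta^2 .
\end{equation}

{\bf Step 3.} The Michael-Simon inequality \cite{MS}, after an isometric embedding, states that
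\[
\|F\|_{L^{n/(n-1)}(\Gamma)}\leq C\int_\Gamma|\nabla^\Gamma F|+(1+|H|)|F|
\]
for compactly supported $F$. Apply it to $F=\eta^2z'^2$, where $\eta$ is supported in $\C^8$ and equals $1$ on $\C^9\cap\{|z|\leq\tau\}$. By \eqref{twonorms} and \eqref{L1},
\[
\|\eta z'\|_{L^{2n/(n-1)}(\Gamma)}\lesssim\theta .
\]
Since $\frac12=\beta+(1-\beta)\frac{n-1}{2n}$, interpolation with the $L^1$ bound in \eqref{twonorms} gives $\int_\Gamma\eta^2z'^2\lesssim\theta^{2+2\beta}$. By \eqref{transfer},
\[
\int\eta^2z'^2\,d\omega\lesssim\theta^{2+2\beta}+\ep .
\]
Finally, $\eta=1$ on $\{y'\in D^{10},\ |z'|<2\tau\}$, except where $\rho$ is exponentially small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unstable}]
Fix a large $k$. Start from $\Lambda_0=D_{r_0}$ and apply Lemma \ref{improve} repeatedly, with
\[
\delta_j=2^{-j}r_0/40,\qquad r_{j+1}=r_j+10\delta_j\leq3r_0/2 .
\]
Put $x_j=\Theta(\Lambda_j,r_j)^2$. Then $x_0\to0$ as $k\to\infty$. As long as $x_j^{1+\beta}>\ep$, the lemma gives
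\[
x_{j+1}\leq CL_0^{\,j}x_j^{1+\beta},\qquad L_0=2^{\max\{\ell,\ell_0\}} .
\]

Let $L_1=\max\{L_0^{1/\beta},4L_0^2\}$. Once $CL_1x_0^\beta\leq1$, induction gives $x_j\leq x_0L_1^{-j}$. Consequently the excess is small at every step and $\|\zeta_j\|_{C^6}\leq Cx_0^{1/2}$, so the lemma remains applicable. Since $x_j\geq\ep$, we reach an index with $x_j^{1+\beta}\leq\ep$.

Apply Lemma \ref{improve} one more time, now with the fixed value $\delta=r_0/40$. We obtain a reference with $r\leq2r_0$ and $\theta^2\leq C\ep$, where $C$ is independent of $k$. For this reference and the same $\delta$, Lemma \ref{close} gives $\int_{D^5}\chi\,(f_m-f_1)\leq C\ep$. This contradicts Lemma \ref{apart}.
\end{proof}

\section{The strictly stable case: Proof of Theorem \ref{main1}}

The next result is due to Guaraco, Marques and Neves \cite{GMN}. We include a short proof in our setting.

\begin{prop}\label{strict}
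If $\Sigma$ is compact, then $\widetilde\Sigma$ is not strictly stable.
\end{prop}

\begin{proof}
Suppose $-J\varphi=\lambda\varphi$ on $\widetilde\Sigma$, with $\varphi>0$ and $\lambda>0$. Work in Fermi coordinates on the whole of $\widetilde\Sigma\times(-2\tau,2\tau)$, where $\Delta z=-Sz+O(z^2)$. Extend $Z=-\nabla_\Sigma\log\varphi$ independently of $z$. Then $\langle\nabla_eZ,e\rangle=0$, and on $\widetilde\Sigma$
\[
\Div_\Sigma Z-|Z|^2-S=\lambda .
\]

Use $X=ze+z^2Z$ in \eqref{stress}, with a vertical cutoff. By \eqref{bracket}, the integrand is
\[
|\nabla'\psi|^2+\frac q2-2z\psi_z\,Z\cdot\nabla'\psi+z^2(\Div_\Sigma Z-S)+O\big(\tau(|\nabla'\psi|^2+z^2+|q|)\big).
\]
Complete the square and use $\psi_z^2\leq1+q_-$. For small $\tau$ the integrand is at least $\lambda z^2/2-Cq_-$. Theorem \ref{key}(a), which also holds near $P$, now gives $\int z^2\,d\omega\leq C\ep^2$.

Let $D$ be a small ball away from $P$, let $\Lambda=D_{r_0}$, and fix $\delta$. Then $\theta^2\leq C\ep$. By \eqref{transfer} with $F=\eta|z|$,
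\[
\int_{\Gamma\cap\C^5}|z|\leq C\int|z|\,d\omega+C\ep\leq C\ep .
\]
Hence $\int_{D^5}\chi\,(f_m-f_1)\leq C\ep$, contradicting Lemma \ref{apart}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{unstable}, $\widetilde\Sigma$ is stable. If it is compact, its first eigenvalue is zero by Proposition \ref{strict}, and the first eigenfunction is a positive Jacobi field.

If it is not compact, we argue as in \cite{FS}. Solve $J\varphi=0$ with boundary value $1$ on an exhaustion by smooth domains. These solutions are positive by stability. Normalize them at a point and pass to the limit using the Harnack inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Part (ii) is immediate. For (i), suppose that a component $\Sigma$ has multiplicity at least two. The singular set is $\Hn^{n-2}$-null, and $\|V\|(B_r)\leq Cr^n$ by monotonicity. So there are cutoffs $\eta_j\in C_c^{0,1}(\widetilde\Sigma)$ with $\eta_j\to1$ and $\int|\nabla\eta_j|^2\to0$. Stability gives $\int S\leq0$, which is impossible when $\Ric>0$. Thus the density is one a.e., and its parity shows that $\|V\|=\Hn^n\llcorner\partial^*E$.
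\end{proof}

\part{Estimates on the defect: Proof of Theorem \ref{key}}

We return to a general function $h$.

\section{A Modica type inequality}

Here we prove part (a), which does not use the index bound.

By \eqref{veq}, the positive functions $1\pm v$ solve linear equations with bounded coefficients at scale $\ep$. The Harnack inequality and gradient estimates give $\ep|\nabla v|\leq C\rho$, that is, $|\nabla\psi|\leq C$. Schauder estimates give $\ep^j|\nabla^jv|\leq C_j$, and hence the bound on $\nabla^2\psi$.

Since $1-u^2=\rho+O(\ep)$, the energy bound gives $\omega(M)\leq C$. Integrating \eqref{rhoeq} against $w^2$ gives $\int\rho\leq C\int\rho^2$. Therefore
\begin{equation}\label{rhoL1}
\int_M\rho\,dx\leq C\ep .
\end{equation}

Consider the operator
\[
\mathcal Lf=\ep^2(w\rho)^{-2}\Div(w^2\rho^2\nabla f)=\ep^2\Delta_wf-4\ep v\,\nabla\psi\cdot\nabla f .
\]
The Bochner formula for $\Delta_w$ and \eqref{psieq} give
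\begin{equation}\label{qeq}
\mathcal Lq=4\rho|\nabla\psi|^2q-2\ep^2|\nabla^2\psi|^2+O(\ep^2).
\end{equation}
The last term collects the Ricci curvature and the derivatives of $w$ and $\hat h$. From $\ep\nabla\log\rho=-2v\nabla\psi$ we also get
\[
\mathcal L\log\rho=-2\rho|\nabla\psi|^2+4v^2(w^2+|\nabla\psi|^2)+2\ep v\hat h\geq(4v^2-2\rho)|\nabla\psi|^2-C\ep .
\]

The following lemma replaces Modica's inequality \cite{Mo}.

\begin{lem}
There is a constant $C_1$ such that $q\geq-C_1\ep^2(2-\log\rho)$ on $M$.
\end{lem}

\begin{proof}
Suppose that $q+C_1\ep^2(2-\log\rho)$ has a negative minimum. At that point $q<-2C_1\ep^2$ and $|\nabla\psi|^2>w^2\geq1/2$. Applying $\mathcal L$ there and using $6\rho+4v^2\geq4$, we obtain
\[
0\leq\ep^2\big[C-C_1(6\rho+4v^2)|\nabla\psi|^2+CC_1\ep\big]\leq\ep^2(C-2C_1+CC_1\ep).
\]
This is false if $C_1$ is large and $\ep$ is small.
\end{proof}

Consequently $\rho^2q_-\leq C\ep^2\rho$. By \eqref{rhoL1}, $\int q_-\,d\omega\leq C\ep^2$. This proves (a).

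\section{Reduction of the stability condition}

In this section $K$ is enlarged slightly, inside $M\setminus P$, whenever a cutoff is needed.

\subsection{The interaction is small}
Subtracting the equations for $a$ and $b$ gives $\ep^2\Delta w=I'w$, where $I'$ is the slope of $I$. Differentiating \eqref{cubic} in $u$ gives
\[
W''(u)-I'=4v(w^2v+3w\bar a)-2w^2\rho .
\]
Together with \eqref{rhoeq}, these show that $(\ep^2\Delta-W''(u))(w\rho)=2w\rho^2q$. Therefore
\begin{equation}\label{test}
\mathcal Q(w\rho\eta)=\ep^2\int w^2\rho^2|\nabla\eta|^2-2\int w^2\rho^3q\,\eta^2 .
\end{equation}
By \eqref{stab} and part (a),
\begin{equation}\label{toda}
\int_K\rho|q|\,d\omega\leq C\ep^2 .
\end{equation}
This is our substitute for the stability inequality of the Toda system in \cite{WW1}.

By the Cauchy inequality and \eqref{rhoL1},
\[
\int_K|q|\,d\omega\leq\Big(\int_K\rho|q|\,d\omega\Big)^{1/2}\Big(\frac1\ep\int_M\rho|q|\,dx\Big)^{1/2}\leq C\ep .
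\]
Since $\ep\nabla u=w\rho\nabla\psi+O(\ep^2)$, we have $e_\ep(u)=\ep^{-1}\rho^2(1-q/2)+O(\rho+\ep)$. This proves (b).

\subsection{Derivatives of the defect}
Multiply \eqref{qeq} by $\ep^{-2}w^2\eta^2$ and integrate with respect to $\omega$. The left hand side becomes $-2\int w^2\eta\nabla\eta\cdot\nabla q\,d\omega$, and $|\nabla q|\leq C(1+|\nabla^2\psi|)$. By \eqref{toda} and the Cauchy inequality,
\begin{equation}\label{hess}
\int_K|\nabla^2\psi|^2\,d\omega\leq C .
\end{equation}

If $|v(x)|\leq1/2$, then $|v|\leq3/4$ on $B_{2c\ep}(x)$. On this ball \eqref{qeq} is a uniformly elliptic equation, with coefficients that are smooth at scale $\ep$. The gradient of its Green function is integrable, so
\[
\int_{B_{c\ep}(x)}|\nabla q|\leq C\int_{B_{2c\ep}(x)}\Big(\frac{|q|}\ep+\ep|\nabla^2\psi|^2+\ep\Big).
\]
Summing over a covering with bounded overlap, and using \eqref{toda} and \eqref{hess}, we get
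\begin{equation}\label{gradq}
\int_{K\cap\{|v|\leq1/2\}}|\nabla q|\,d\omega\leq C\ep .
\end{equation}

\subsection{Level sets}
On $\{|v|\leq1/2\}$, at points where $\nabla\psi\neq0$, we have $|\nabla\psi||A|\leq|\nabla^2\psi|\leq C/\ep$ and
\[
|\nabla\psi|H=\Delta\psi-\nabla^2\psi(\nu,\nu),\qquad \nabla^2\psi(\nu,\nu)=\frac{\partial_\nu(w^2-q)}{2|\nabla\psi|}.
\]
Where $|\nabla\psi|\geq1/2$, these formulas and \eqref{psieq} give
\[
|H+h|\leq C\Big(\frac{|q|}\ep+|\nabla q|+\ep\Big).
\]
Where $|\nabla\psi|<1/2$, we have $q\geq1/2$, and hence $|\nabla\psi|(1+|A|)\leq C|q|/\ep$.

By \eqref{coarea} and \eqref{toda}--\eqref{gradq}, the bounds \eqref{L1}, \eqref{L2} and
\begin{equation}\label{qlevel}
\int_{\Gamma_t\cap K}|q|\leq C\ep
\end{equation}
hold on average in $t$. By the Chebyshev inequality and Sard's theorem, they hold for a set of regular values of measure at least $1/2$.

It remains to prove \eqref{transfer} for such a value $t$. Let
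\[
\Phi(s)=\int_{-1}^s(1-r^2)\,dr-\sigma1_{\{s>t\}} .
\]
Then $|\Phi(s)|\leq C(1-s^2)^2$. Apply the divergence theorem to $F\,\Phi(v)\nabla\psi$ on both sides of $\Gamma_t$. This gives
\[
\int F|\nabla\psi|^2\,d\omega-\sigma\int_{\Gamma_t}F|\nabla\psi|=-\int\Phi(v)\big(\nabla F\cdot\nabla\psi+F\Delta\psi\big)\,dx .
\]
By \eqref{psieq} and part (b), the right hand side is at most
\[
C\|F\|_{\rm Lip}\int_K(\ep+|q|)\,d\omega\leq C\ep\|F\|_{\rm Lip}
\]
in absolute value. Finally, $|\nabla\psi|$ and $|\nabla\psi|^2$ differ from $1$ by $O(|q|+\ep^2)$. So (b) and \eqref{qlevel} yield \eqref{transfer}. The proof of Theorem \ref{key} is complete. \qed

\end{document}
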